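\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\title{Sharp Conditions for Boundedness and Separation\\ for Point Vortex Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

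\begin{document}
\maketitle
\begin{abstract}
For eight or more point vortices in the plane and almost every choice of masses, we determine when all solutions are bounded and when all solutions stay uniformly away from collisions. The first happens exactly when the masses have one sign, or when one mass is opposite in sign to all the others and outweighs them. The second happens exactly when the masses have one sign. In all other cases we construct global solutions that violate the bound at a polynomial rate.
\end{abstract}

\section{Introduction}
This paper is about a priori bounds for point vortices in the plane, which we identify with $\mathbb C$. Given nonzero real masses $m_1,\ldots,m_n$, the positions evolve by
\begin{equation}\label{ode}
\dot z_i=\sum_{j\ne i}\frac{\ii\, m_j}{\ \overline{z_i-z_j}\ }.
\end{equation}
A solution is always taken on its maximal forward interval of existence. We ask two questions.
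\begin{enumerate}
\item For which masses is every solution bounded?
\item For which masses is every solution \emph{separated}, meaning that $\inf_t\min_{i\ne j}|z_i-z_j|>0$?
\end{enumerate}

We first recall what is known; see \cite{MP} for background. The flow conserves
\begin{enumerate}
\item the impulse $\sum m_iz_i$,
\item the second moment $I=\sum m_i|z_i|^2$,
\item the energy $H=\sum_{i<j}m_im_j\log|z_i-z_j|$.
\end{enumerate}
For masses of one sign, these make every solution bounded and separated \cite{MP}. Zbarsky \cite{Z} proved global existence and boundedness for a second family of masses. Together, the two families are the masses of nonzero sum for which $I$ is a definite form on configurations centered at the origin.

\begin{condition}[Definiteness Condition]
Either all masses have the same sign, or one mass is opposite in sign to all the others and exceeds their sum in absolute value.
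\end{condition}

The classical unbounded solutions are translating pairs and self-similar spirals \cite{Aref,NS}. They need exact relations among the masses, which are excluded by the following two conditions from \cite{Z}. We write $m_S=\sum_{i\in S}m_i$.

\begin{condition}[No Translation Condition]
$m_S\neq0$ for every nonempty $S$.
\end{condition}
\begin{condition}[No Spiral Condition]
$\sum_{i<j}m_{S_i}m_{S_j}\ne0$ for every family of two or more disjoint nonempty sets $S_i$.
\end{condition}

Under the first condition, solutions grow at most like $\sqrt t$ (see \cite{Z}, which builds on \cite{MP}, and the related estimates in \cite{DG}). Under both, three vortices are always bounded and separated; see \cite{Aref,GS} for this integrable case. If the negative masses are much smaller than the positive ones, \cite{Z} gives global existence and growth $O(t^{a})$ for some $a<1/2$. For generic masses, a set of initial data of positive measure gives quasiperiodic motion \cite{Kh}, and hierarchical configurations persist for long times \cite{IS}. All of this would be consistent with every solution being bounded for generic masses. We show that, instead, the known sufficient conditions are also necessary.

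\begin{theorem}\label{thm:main}
Let $n\ge8$. For all masses in an open subset of $\R^n$ of full measure, the following hold, with the center of mass placed at the origin.
\begin{enumerate}
\item Every solution is bounded if and only if the Definiteness Condition holds.
\item If that condition fails, there is $c>0$ such that every level set of $(H,I)$ contains a global solution with
\[
\max_i|z_i(t)|=t^{c+o(1)}\qquad(t\to\infty).
\]
It also contains a global solution for which $\max_i|z_i(t)|$ has finite $\liminf$ and infinite $\limsup$.
\item Every solution is separated if and only if all masses have the same sign. If they do not, there are $c'>0$ and a global solution with
\[
\min_{i\ne j}|z_i(t)-z_j(t)|=t^{-c'+o(1)}.
\]
\end{enumerate}
\end{theorem}

No mass is assumed to be small. The exponents are explicit, and the construction works for all $n\ge5$ under a combinatorial assumption (Theorem~\ref{thm:rates}). Eight vortices are needed only to guarantee that assumption. This suggests the following.

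\begin{conjecture}
The two equivalences in Theorem~\ref{thm:main} hold for all $n\ge5$.
\end{conjecture}

The construction is a form of Arnold diffusion. The idea of gaining energy from a slow forcing by timing homoclinic excursions goes back to Mather; see \cite{BT,DLS,GT}. Section~\ref{sec:steer} is a version of the separatrix map method \cite{Tr}. Melnikov integrals were used for vortices in \cite{Zi,CMNO}. The decomposition into clusters and the size of the energy exchange between them come from \cite{Z}. Beyond these ideas, we need to prove that almost every relevant triple of vortices can be steered, and that one such triple controls all other length scales of the system at once, for infinite time.

\subsection{Brackets and notation}
Let $[n]=\{1,\ldots,n\}$. For $S\subseteq[n]$, let $z_S$ be the center of mass and $Q(S)=\sum_{i<j\in S}m_im_j$. Put $z_{ij}=z_i-z_j$. Negating the masses and conjugating the positions maps solutions to solutions.

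For a real function $G$, let $X_G$ be the vector field $m_i\dot z_i=2\ii\,\partial G/\partial\bar z_i$, so that \eqref{ode} is $X_H$. The bracket $\{G',G\}=X_GG'$ is antisymmetric, and we extend it bilinearly to complex functions. In linear coordinates with $I=\sum\mu_j|y_j|^2$, the field $X_G$ has the same form, with masses $\mu_j$. Solutions satisfy
\begin{equation}\label{virial}
\sum m_i\bar z_i\dot z_i=\ii\,Q([n]).
\end{equation}
The letters $c,C$ denote positive constants that may change from line to line, and $x\asymp y$ means $cy\le x\le Cy$.

\section{Examples}
This section is only motivation. Take five masses near $(1,1,1,1,-\mu)$ with $\mu>0$ small. Let the first three form a cluster of size $r$, at distance about $R\gg r$ from the other two. From far away we see three vortices with an indefinite second moment, so conservation of $I$ does not restrict $R$. Conservation of $H$ roughly fixes $3\log r+3\log R$. The system can therefore expand if the cluster contracts.

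Energy passes between the two scales at a rate of at most $Cr^2/R^4$ \cite[Section 5]{Z}, and it normally averages out because the cluster spins quickly. However, the cluster has an unstable rigidly rotating state. It can leave this state and return to it, and the phase at which it leaves decides the sign of the energy it gains. By choosing these phases we nearly attain the maximal rate, which here gives $R\approx t^{1/6}$.

Now suppose that one large negative mass keeps the system bounded. A cluster with $Q>0$ and a cluster with $Q<0$ can still contract together at constant total energy. This is how separation fails.

In general, we arrange the vortices outside the active triple in two clusters of nested binaries. Each binary modulates the strain on the triple at its own frequency, and so the triple can exchange energy with each of them separately.

\section{Three vortices}\label{sec:three}
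In this section the only vortices are $A=\{1,2,3\}$, and $Q=Q(A)$. Let $J=\sum_{i<j}m_im_j|z_{ij}|^2$, which is conserved. Where $J\ne0$, put
\[
F=H-\frac Q2\log|J|,\qquad P=\sum_{i<j}m_im_jz_{ij}^2\Big(\frac1{|z_{ij}|^2}-\frac QJ\Big).
\]
We use the size $r=|J|^{1/2}$, the angle $\theta=\arg z_{21}$ and the shape $\zeta=z_{31}/z_{21}$. Then $F=F(\zeta)$ and $P=e^{2\ii\theta}P_0(\zeta)$. Since $X_J$ is a rigid motion,
\begin{equation}\label{shape}
\dot\zeta=X_F\zeta=\frac{2\ii J}{m_1m_2m_3|z_{21}|^4}\,\frac{\partial F}{\partial\bar\zeta}.
\end{equation}
In the time $\tau=t/r^2$ the equations take the form $\zeta'=f(\zeta)$, $2\theta'=\omega(\zeta)$.

If $m_A\neq0$, then $X_J$ is rotation about $z_A$ at rate $2m_A$. Define the quadrupole moment
\[
D=\sum_i m_i(z_i-z_A)^2=\frac1{m_A}\sum_{i<j}m_im_jz_{ij}^2=r^2e^{2\ii\theta}D_0(\zeta).
\]
From \eqref{ode} we get $X_HD=2\ii\sum_{i<j} m_im_jz_{ij}^2/|z_{ij}|^2$. With $\omega_*=2Qm_A\sgn J$, this gives
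\begin{equation}\label{quad}
X_FD=2\ii P,\qquad X_HD=\ii\omega_*D/r^2+2\ii P.
\end{equation}
At a critical point of $F$ we have $X_F=0$, so $P_0=0$ and $\omega=\omega_*$.

A \emph{separatrix} is a nonconstant solution $\zeta_*(\tau)$ that tends to nondegenerate saddles of $F$ in both time directions. Its Melnikov integral is
\[
\cM=\int_{\R}P_0(\zeta_*)e^{\ii\Psi}\,d\tau,\qquad\Psi'=\omega(\zeta_*).
\]
The integral converges absolutely, and $|\cM|=|\int P\,d\tau|$ does not depend on the choice of $\Psi$.

\begin{definition}
A triple of masses is \emph{steerable} if $m_AQ\ne0$ and there is a cycle of separatrices, each with $\cM\ne0$. A single homoclinic orbit counts as a cycle.
\end{definition}

\begin{lemma}\label{lem:triple}
Among the triples that have one sign or satisfy $Q<0$, an open subset of full measure consists of steerable triples.
\end{lemma}
\begin{proof}
We continue $|\cM|^2$ analytically in the masses to a point where it can be shown to be nonzero.

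\emph{Analyticity.} The functions $f,\omega,P_0$ are real analytic in $\zeta$ and the masses $m$ wherever $J\ne0$, even if $m_A=0$ or $m_3=0$. Near $m_3=0$ we replace the first integral $F$ by $(F+\frac Q2\log|m_1m_2|)/m_3$, which is analytic there.

Suppose that a separatrix joins a saddle to itself or to its complex conjugate. The local unstable and stable orbits have parametrizations $U^\pm(e^{\pm\lambda\tau},m)$ with $U^\pm$ and $\lambda>0$ analytic \cite{CFL}. For nearby masses the two saddles still have the same level of $F$. The unstable orbit passes close to the stable branch, and hence lies on it. The time shift between the two parametrizations is analytic by the implicit function theorem. On each tail, the integrand of $\cM$ is $e^{\ii\omega_*\tau}$ times an analytic function of $(e^{-\lambda|\tau|},m)$ that vanishes with its first argument. The integral thus converges uniformly for nearby complex $m$, and $|\cM|^2$ is real analytic.

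\emph{Critical points.} Let $l_i$ be the length of the side opposite vortex $i$. When $J/Q>0$, scale each shape so that $J=Q$. Critical points of $F$ then correspond to critical points, on configuration space, of
\[
H-J/2=m_1m_2m_3\,G,\qquad G=\sum_i m_i^{-1}\big(\log l_i-l_i^2/2\big).
\]
The noncollinear ones are the two equilateral triangles of side $1$. For a collinear one, give the $l_i$ signs so that $\sum l_i=0$. Then
\begin{equation}\label{mult}
m_i^{-1}(l_i^{-1}-l_i)=\lambda\qquad(i=1,2,3)
\end{equation}
for some $\lambda$, which is nonzero because three numbers $\pm1$ cannot sum to zero. We will also use that a nonperiodic orbit in a compact part of a level set of $F$ tends to a critical point.

\emph{The case $Q<0$.} We may assume $m_1,m_2>0>m_3$. Put $a=-m_3/m_1$ and $b=-m_3/m_2$, so that the parameter region is the connected set $a,b>0$, $a+b>1$. Let $s_i=l_i^2$ and $g(s)=s-1-\log s$. The normalization $J=Q$ reads $s_3-1=a(s_1-1)+b(s_2-1)$, and then
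\[
2H/(m_1m_2)=ag(s_1)+bg(s_2)-g(s_3).
\]
At $s_1=s_2=1$ the Hessian is $a\,ds_1^2+b\,ds_2^2-ds_3^2$, with determinant $ab(1-a-b)<0$. So the equilateral shapes are nondegenerate saddles. Since $ds_3\ne0$ on the null directions, each has exactly one unstable branch entering $\{s_3<1\}$. The branch stays there, because $H=0$ and $s_3=1$ force $s_1=s_2=1$.

The set $\{H=0,\ s_3\le1\}$ is compact and free of collisions. Indeed, on it $a+b-1\le as_1+bs_2\le a+b$ and $s_3=s_1^as_2^b$. If one $s_i$ tended to $0$, then two would, and so all three would by the triangle inequality. This is impossible.

This set contains no collinear critical point. At such a point, \eqref{mult} and $H=0$ would give $\sum l_i\varphi(l_i^2)=0$, where $\varphi(s)=\log s/(s-1)$. But $\varphi$ is strictly decreasing, so for $x,y>0$,
\[
x\varphi(x^2)+y\varphi(y^2)>(x+y)\varphi((x+y)^2).
\]
Hence our two branches end at equilateral shapes, and they contain a cycle.

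We evaluate both integrals at the masses $(1,1,-2)$. Rotate so that the conserved quantity $X=z_1+z_2-2z_3$ is real. Then $\sum m_im_jz_{ij}^2=-X^2=J$. With $h=\im z_{13}=-\im z_{23}$, we find
\[
\re P=-2\sum_{i<j}m_im_j\frac{(\im z_{ij})^2}{|z_{ij}|^2}
=-2h^2\Big(\frac4{s_3}-\frac2{s_1}-\frac2{s_2}\Big)
=-2h^2\Big(\frac4{s_3}-\frac{s_3+3}{\sqrt{s_3}}\Big).
\]
Here we used $2(s_1+s_2)=s_3+3$ and $s_1s_2=\sqrt{s_3}$. The last bracket is positive for $s_3<1$, and $h\not\equiv0$. So neither integral vanishes identically in the masses.

\emph{The case of one sign.} Up to symmetries and a closed null set, $0<m_3<\min(m_1,m_2)$. Now $G$ is strictly concave in $(l_1,l_2,l_3)$, and the equilateral shapes are its only global maxima. There is exactly one collinear critical point with vortex $j$ in the middle. It maximizes $G$ on the plane $l_j=l_i+l_k$; call its value $G_j$. By \eqref{mult}, $l_i,l_k<1<l_j$. The Hessian of $F$ there is diagonal by reflection symmetry, and negative along the line. When vortex $j$ moves off the line, the second derivative of $F$ is
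\[
\sum_{i\ne j}m_im_j(|z_{ij}|^{-2}-1)>0.
\]
So this point is a nondegenerate saddle.

Let $\gamma(x)=\max_{l>0}(\log l-l^2/2+xl)$, so that $\gamma'(x)+\gamma'(-x)=\sqrt{x^2+4}$. Lagrange duality gives
\[
G_j=\min_{\lambda>0}\Big[\sum_i m_i^{-1}\gamma(-m_i\lambda)+\int_0^\lambda\sqrt{m_j^2x^2+4}\,dx\Big].
\]
Thus $G_3<G_1,G_2$. The level set of the saddle with vortex $3$ in the middle is compact, because $F\to-\infty$ at collisions, and it contains no other critical point. So the unstable branch of this saddle that enters $\im\zeta>0$ is homoclinic.

We continue this orbit along the masses $(1,1,\mu)$ down to $\mu=-1/2$. Let $-1/2\le\mu\le0$, so that $Q=1+2\mu\in[0,1]$. Write $2\zeta-1=\sqrt\rho\,e^{\ii\vartheta}$. Up to an affine change, the first integral is
\[
\log\frac{\rho^2-2\rho\cos2\vartheta+1}{V(\rho)},\qquad V(\rho)=\Big(1+\frac{\mu\rho}{2+\mu}\Big)^{Q/\mu},
\]
with $V=e^{\rho/2}$ for $\mu=0$. Its level set through $\rho=0$ is
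\[
2\cos2\vartheta=\Gamma(\rho):=\rho-\frac{V(\rho)-1}{\rho}.
\]
We have $\Gamma(0)=-Q/(2+\mu)\in[-1/2,0]$, so $\rho=0$ is a nondegenerate saddle. The Taylor coefficients of $V$ are nonnegative, so $\Gamma$ is concave.

Moreover $\Gamma$ exceeds $2$ somewhere in the disc $J>0$. For $Q=0$ this disc is $\rho<3$, and $\Gamma(\rho)=\rho$. For $Q>0$ take $\rho=3+Q$, where
\[
V=Q^{-2Q/(1-Q)}\le e^{2\sqrt Q}<(2+Q)^2=(\rho-1)^2,
\]
with $V=e^2$ at $Q=1$. It follows that $\Gamma'>0$ up to and including the first point where $\Gamma=2$. The level set therefore contains two homoclinic loops through the saddle.

At $\mu=-1/2$ we have $\omega_*=0$, so \eqref{quad} gives $2\ii\int P\,dt=D(+\infty)-D(-\infty)$. Both limits have the form $z_{21}^2/2\neq0$. Identity \eqref{virial}, in the coordinates $z_{21}$ and $z_3-(z_1+z_2)/2$, reads $3\,d\theta=\rho\,(d\theta+d\vartheta)$. Along a loop $\rho=2\cos2\vartheta$ the total rotation is thus
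\[
|\Delta\theta|=\int_{-\pi/4}^{\pi/4}\frac{2\cos2\vartheta}{3-2\cos2\vartheta}\,d\vartheta\in(0,\pi).
\]
So $\cM\ne0$ at $\mu=-1/2$. By analyticity along the segment, $\cM$ does not vanish identically for $0<\mu<1$. Hence $\cM\neq0$ on an open subset of full measure of the convex region $0<m_3<\min(m_1,m_2)$.
\end{proof}

\section{Clusters}\label{sec:clusters}
From now on $n\ge5$, the No Translation and No Spiral Conditions hold, and $z_{[n]}=0$. Fix a partition $[n]=A\sqcup B_1\sqcup B_2$ into nonempty sets, where $A$ is a steerable triple. We keep the notation of Section~\ref{sec:three} for $A$, and write $H_A$ for its internal energy. Put $\ell_0=\log r$ and $q_0=Q(A)$, so that $H_A=F+q_0\ell_0$.

Order the elements of $B_1$ and of $B_2$. A \emph{node} is an initial segment of either list with at least two elements. Put $N=n-4$, and number the nodes $1,\ldots,N-1$ so that each precedes those containing it. For node $j$, let $y_j=e^{\ell_j+\ii\phi_j}$ be the position of its last vortex relative to the center of mass of its other vortices. If these two parts have masses $m$ and $m'$, put $q_j=mm'$ and $\mu_j=q_j/(m+m')$. The field $X_G$ has components
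\begin{equation}\label{polar}
\dot\ell_j=-\frac{\partial_{\phi_j}G}{\mu_je^{2\ell_j}},\qquad
\dot\phi_j=\frac{\partial_{\ell_j}G}{\mu_je^{2\ell_j}}.
\end{equation}

The \emph{outer system} consists of three vortices with masses $M_0=m_A$, $M_1=m_{B_1}$, $M_2=m_{B_2}$, placed at the three centers of mass. Let $H_\out$ and $I_\out$ be its energy and second moment, and put $q_N=\sum_{i<j}M_iM_j\ne0$. Then
\[
\sum_{j=0}^Nq_j=Q([n]),\qquad I=J/m_A+\sum_{j=1}^{N-1}\mu_j|y_j|^2+I_\out.
\]
Let $Z_i=z_A-z_{B_i}$. We use the coordinates $Z_2=e^{\ell_N+\ii\phi_N}$ and $\xi=Z_1/Z_2$, and set
\[
R=e^{\ell_N},\qquad \Sigma_\out=\frac{M_1}{Z_1^2}+\frac{M_2}{Z_2^2},\qquad \iota=I_\out\, e^{-2H_\out/q_N}.
\]
The function $\iota$ depends only on $\xi$.

\begin{definition}
A \emph{track} is a closed curve $\cK\subset\mathbb C\setminus\{0,1\}$ that is a regular component of a level set $\{\iota=\iota_0\}$, such that $\Sigma_\out\ne0$ on $\cK$ and $|\Sigma_\out|$ is nonconstant along every solution of the outer system with shape on $\cK$.
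\end{definition}

\begin{lemma}\label{lem:track}
A track always exists. Among the triples $(M_0,M_1,M_2)$ that fail the Definiteness Condition, an open subset of full measure has a track with $\iota_0=0$.
\end{lemma}
\begin{proof}
Near $\xi=1$, the function $\log|\iota|$ is a nonzero multiple of $\log|\xi-1|$ plus a smooth function. Its level curves there are regular and encircle $1$. By \eqref{shape}, each is a single orbit of the shape flow. Let $y=z_{B_1}-z_{B_2}$, $Z=z_A-z_{B_1\cup B_2}$ and $\mu=M_1M_2/(M_1+M_2)$. For $|Z|=1$ and small $y$,
\[
\Sigma_\out=\frac{M_1+M_2}{Z^2}+\frac{3\mu y^2}{Z^4}+O(|y|^3),\qquad
\frac{d}{dt}\log|\Sigma_\out|=\re\frac{6\ii\mu\,y}{\bar y\,Z^2}+O(|y|).
\]
Since $\arg(y/Z)$ takes all values on these curves, the small ones are tracks.

If $I_\out$ is indefinite, it vanishes on the circle
\[
M_0M_1|\xi|^2+M_1M_2|\xi-1|^2+M_0M_2=0.
\]
By the No Translation Condition this circle avoids $0$ and $1$, and its center $M_2/(M_0+M_2)$ is neither of these points. The shape flow has no fixed point on it, since at such a point \eqref{virial} would give $q_N=0$. The zeros of $\Sigma_\out$ satisfy $\xi^2=-M_1/M_2\neq 1$. Given $M_1,M_2$, one of them lies on the circle for at most two values of $M_0$.

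If $|\Sigma_\out|$ is constant along a solution, then
\[
|\Sigma_\out|^2e^{4H_\out/q_N}=|M_1+M_2\xi^2|^2\,(|\xi|^2)^{2M_0M_1/q_N-2}\,(|\xi-1|^2)^{2M_1M_2/q_N}
\]
is constant on the circle. There the first factor is a polynomial of degree at most $2$ in $\re\xi$, while $|\xi|^2$ and $|\xi-1|^2$ are nonconstant affine functions of $\re\xi$ with different zeros. Comparing the poles of the logarithmic derivative forces $2M_1M_2/q_N\in\{-1,-2\}$. This is again a closed null set of masses.
\end{proof}

Fix a track $\cK$, and a compact tubular neighborhood $\cK'$ on which the two properties of $\Sigma_\out$ still hold. Fix a compact neighborhood $\mathcal U$ of the cycle of separatrices that avoids collisions and $\{J=0\}$. Given exponents
\begin{equation}\label{exponents}
a_0<a_1<\cdots<a_N,\qquad\sum_{j=0}^Nq_ja_j=0,
\end{equation}
we work in the regions
\[
\cR_\Lambda=\{\,|\ell_j-a_j\Lambda|\le C_0\text{ for all }j,\ \ \xi\in\cK',\ \ \zeta\in\mathcal U\,\},\qquad\Lambda\ge\Lambda_0.
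\]
The constant $C_0$ is fixed in Section~\ref{sec:rates}. The number $\Lambda_0$ is chosen last, and $o(1)$ refers to $\Lambda_0\to\infty$ in the estimates below. Define the strain on the triple and two small parameters by
\[
\Sigma=\sum_{l\notin A}\frac{m_l}{(z_A-z_l)^2},\qquad\eps=r^2|\Sigma|\asymp e^{-2(a_N-a_0)\Lambda},\qquad\nu=\eps^\delta.
\]
Here $0<\delta\le1/2$ is so small that $e^{\ell_j-\ell_{j+1}}\le C\nu$ for all $j$. We write $O_*(h)$ for a function which, together with each of its derivatives in $(\zeta,\theta,\ell_j,\phi_j,\xi)$, is bounded by a constant times $h$, uniformly in $\Lambda$.

Let $H_e$ be the energy of the \emph{environment}, the system of $n-2$ vortices in which $A$ is replaced by a mass $m_A$ at $z_A$. Expanding the logarithms gives
\begin{equation}\label{split}
\begin{aligned}
H&=H_A+H_e+W,&\qquad W&=-\tfrac12\re(\Sigma D)+O_*(r^3/R^3),\\
H_e&=\sum_{j=1}^{N-1}q_j\ell_j+H_\out+O_*(\nu),&\Sigma&=\Sigma_\out(1+O_*(\nu)).
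\end{aligned}
\end{equation}

The next lemma shows that the environment hardly moves energy between scales on its own. It is an instance of classical averaging; see \cite{Kh,IS} for related normal forms.

\begin{lemma}\label{lem:average}
For every $K$ there are functions of the environment
\[
E_j=q_j\ell_j+O_*(\nu)\quad(1\le j<N),\qquad E_N=H_\out+O_*(\nu)
\]
such that $\sum E_j=H_e$ and $\{E_j,H_e\}=O(\nu^K)$.
\end{lemma}
\begin{proof}
It is enough to construct $E_j$ for $j<N$. We do this by descending induction on $i$, for every Hamiltonian $\mathcal H=\sum_{j=1}^{N-1} q_j\ell_j+H_\out+O_*(\nu)$ that is independent of $\phi_1,\ldots,\phi_{i-1}$. The $E_j$ will be independent of the same angles. For $i=N$, take $E_j=q_j\ell_j$.

Let $i<N$. Let $h$ be $\mathcal H$ minus its mean over $\phi_i$, and suppose that $h=O_*(\nu^k)$ with $k\ge1$. Let $\chi$ be the mean-zero solution of $q_i\partial_{\phi_i}\chi=\mu_ie^{2\ell_i}h$. By \eqref{polar}, $X_\chi$ fixes $\ell_1,\ldots,\ell_{i-1}$. Its components along $(\ell_i,\phi_i)$ are $O_*(\nu^k)$, and those along the variables of larger scale are $O_*(\nu^{k+2})$. After we discard $\phi_1,\ldots,\phi_{i-1}$, on which nothing depends, its time-one map is the identity plus $O_*(\nu^k)$. This map preserves brackets and transforms $\mathcal H$ into
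\[
\mathcal H+\{\mathcal H,\chi\}+O_*(\nu^{2k})=\mathcal H-h+O_*(\nu^{k+1}).
\]
After finitely many such maps, starting from a slightly larger region, we obtain $\mathcal H\circ\Phi=\mathcal H'+O_*(\nu^{K'})$ with $\mathcal H'$ also independent of $\phi_i$. Take the functions $E_j'$ belonging to $\mathcal H'$, and put $E_j=E_j'\circ\Phi^{-1}$. Then $\{E_j,\mathcal H\}=O(\nu^K+e^{-2\ell_1}\nu^{K'})$. This is $O(\nu^K)$ for large $K'$, since $e^{-2\ell_1}$ is at most a fixed power of $1/\nu$.
\end{proof}

Fix $K$ with $\nu^K\le\nu r^2/R^4$, and put $E=(E_1,\ldots,E_N)$. We now compute how the triple changes $E$. For a holomorphic function $g$, the derivative $\partial_{y_j}\sum_{l\notin A}m_lg(z_l)$ is $\mu_j$ times the difference between $g'$ at the last vortex of node $j$ and the mass-weighted mean of $g'$ over the rest of the node. For a node in $B_i$, this gives
\[
y_j\partial_{y_j}\Sigma=6\mu_jy_j^2Z_i^{-4}(1+O_*(\nu)).
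\]
The factor $y_j^2$ cancels the denominator in \eqref{polar}. So all components of $X_{\re\Sigma}$ and $X_{\im\Sigma}$ are $O_*(R^{-4})$. In the same way, the remainder in $W$ contributes $O_*(r^3/R^5)$ to the environment components of $X_W$. Therefore
\begin{equation}\label{Edot}
\dot E=-\tfrac12|\Sigma|\re(\beta\,\Sigma D)+O(\nu r^2/R^4),\qquad
\beta:=\frac{\{E,\Sigma\}}{\Sigma\,|\Sigma|}=O_*(1).
\end{equation}
Up to $O(\nu)$, the components of $b:=\re\beta$ are
\begin{equation}\label{b}
b_j=\re\frac{-6\ii q_j\,e^{2\ii\phi_j}}{Z_i^4\,\Sigma_\out|\Sigma_\out|}\quad(j<N),\qquad
b_N=-\frac{\{\log|\Sigma_\out|,H_\out\}}{|\Sigma_\out|}.
\end{equation}
The triple will be able to move $E$ in the directions $\pm b$. These directions vary enough to span $\R^N$.

\begin{lemma}\label{lem:span}
Given $c_1>0$, there is $c>0$ such that the following holds for large $\Lambda$. If a solution stays in $\cR_\Lambda$ on a time interval of length $c_1e^{2a_N\Lambda}$, and $e\in\R^N$ is a unit vector, then the mean of $|b\cdot e|$ over this interval is at least $c$.
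\end{lemma}
\begin{proof}
Since $b$ is bounded, it suffices to bound the mean of $(b\cdot e)^2$ from below. Take a sequence of solutions and vectors with $\Lambda\to\infty$, and divide lengths by $e^{a_N\Lambda}$ and time by its square. Along a subsequence, the three centers of mass converge to a solution of the outer system with shape in $\cK'$. On this solution $|\Sigma_\out|$ is analytic and nonconstant, so the mean of $b_N^2$ has a positive limit.

By \eqref{Edot}, $E$ changes by $O(\eps)$ on the interval, so $\ell_1,\ldots,\ell_{N-1}$ change by $O(\nu)$. By \eqref{polar}, in rescaled time $\dot\phi_j=(1+o(1))\Omega_j$, with constants $\Omega_j$ such that $|\Omega_j|\to\infty$ and $|\Omega_j/\Omega_{j+1}|\to\infty$. The coefficients of $e^{2\ii\phi_j}$ in \eqref{b} are uniformly Lipschitz and bounded away from zero. An integration by parts now shows that the means of $b_ib_j$ tend to zero for $i\ne j$, and that the means of $b_j^2$ are bounded below.
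\end{proof}

Finally we rewrite the equations in the time of the triple, $d\tau=dt/r^2$. Put $\psi=2\theta+\arg\Sigma$, and let $Y$ collect $\xi$ and all the $\ell_j$ and $\phi_j$. Then $(\zeta,\psi,Y)$ are coordinates, $\eps$ and $\beta$ depend only on $Y$, and
\begin{equation}\label{system}
\zeta'=f(\zeta)+O_*(\eps),\qquad\psi'=\omega(\zeta)+O_*(\nu),\qquad Y'=O_*(\nu).
\end{equation}
Since $\dot F=\{F,W\}=-X_FW$, equations \eqref{quad} and \eqref{split} give
\begin{equation}\label{Fprime}
F'=-\eps\im(P_0e^{\ii\psi})+O_*(\nu\eps).
\end{equation}
They also give $(D_0e^{\ii\psi})'=\ii(\omega_*D_0+2P_0)e^{\ii\psi}+O(\nu)$. Together with \eqref{Edot}, this yields
\begin{equation}\label{Eprime}
\tilde E'=\frac{\eps^2}{\omega_*}\re(\beta P_0e^{\ii\psi})+O(\nu\eps^2),\qquad
\tilde E:=E+\frac{\eps^2}{2\omega_*}\im(\beta D_0e^{\ii\psi}).
\end{equation}

\section{Steering a triple}\label{sec:steer}
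Subtract a constant from $F$ so that it vanishes on the cycle. Near each saddle, take Morse coordinates $(u,s)$ with $F=us$, such that the outgoing separatrix of the cycle is $\{s=0,\ u>0\}$. By \eqref{shape}, $f$ is a positive multiple of $(u,-s)$. Multiply the whole vector field by a positive function of $\zeta$ so that $f=(u,-s)$ near the saddles. If we multiply $\omega$ and $P_0$ by the same function, then \eqref{system}--\eqref{Eprime} and $\cM$ are unchanged, and $\omega$ is still nonzero at the saddles. We again call the new time $\tau$.

Let $C_1$ and $L$ be large constants. An \emph{arc} is a $C^1$ graph $u\mapsto(s,\psi,Y)$ over $0\le u\le e^{-L}$, near one of the saddles, such that
\begin{equation}\label{arc}
|s|+|\partial_us|\le C_1\eps,\qquad|\partial_u\psi|\le C_1,\qquad|\partial_uY|\le C_1\nu.
\end{equation}

\begin{lemma}\label{lem:steer}
There is $C_1$ such that the following holds if $L$, and then $\Lambda_0$, are large enough. Take an arc in $\cR_\Lambda$ on which $Y$ stays a fixed distance from the boundary of its range. Let $Y_0,\eps_0$ be the values at one of its points, and choose a sign $\pm$. Then some closed piece of the arc is carried onto an arc in time $2L+\Lambda^2$. Every orbit from this piece stays in $\cR_\Lambda$ with $Y=Y_0+o(1)$ during this time, and the change in $\tilde E$ is
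\begin{equation}\label{gain}
\frac{\eps_0^2|\cM|}{\omega_*}\big(\pm b(Y_0)+O(e^{-L/2})\big).
\end{equation}
The implied constant does not depend on $L$.
\end{lemma}
\begin{proof}
By \eqref{system}, $Y$ changes by $O(\nu\Lambda^2)=o(1)$, so $\eps=(1+o(1))\eps_0$ throughout.

\emph{The excursion.} Normalize the outgoing separatrix $\zeta_*$ so that $u=e^\tau$ for very negative $\tau$. For large $\tau$ it satisfies $s=c_*e^{-\tau}$ near the next saddle, with $c_*\ne0$. Parametrize part of the arc by $u=e^{\sigma-L}$, where $\sigma\in[-\sigma_0,0]$ and $\sigma_0$ is a large fixed constant. Let
\[
\chi(\sigma)=\psi|_{\tau=0}-\Psi(\sigma-L).
\]
By \eqref{arc}, $-\partial_\sigma\chi$ is within $O(e^{-L})$ of the value of $\omega$ at the saddle. So $\chi$ is strictly monotone and makes several full turns. For fixed $L$ and $0\le\tau\le2L$, continuous dependence in \eqref{system} gives
\[
\zeta=\zeta_*(\sigma-L+\tau)+o(1),\qquad\psi=\chi(\sigma)+\Psi(\sigma-L+\tau)+o(1),\qquad Y=Y_0+o(1),
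\]
with errors in $C^1$ as functions of $\sigma$. Initially $F/\eps_0=us/\eps_0$ is $O(e^{-L})$ in $C^1$. Integrating \eqref{Fprime}, we obtain, again in $C^1$,
\begin{equation}\label{melnikov}
\int_0^{2L}P_0e^{\ii\psi}d\tau=\cM e^{\ii\chi}+O(e^{-L}),\qquad
\frac{F|_{\tau=2L}}{\eps_0}=-\im(\cM e^{\ii\chi})+O(e^{-L}).
\end{equation}
Hence $F|_{\tau=2L}$ has a zero $\sigma_1$, away from the endpoints, where $\cM e^{\ii\chi}=\pm|\cM|+O(e^{-L})$ with the chosen sign.

Restrict to $|\sigma-\sigma_1|\le e^{-L/2}$. At time $2L$ we have $|\partial_\sigma F|\asymp\eps$, $|s|\asymp e^{-L}$ and $|\partial_\sigma s|\le2|s|$. Since $u=F/s$,
\begin{equation}\label{transverse}
|\partial_\sigma u|\ge ce^L\eps,\qquad|\partial_\sigma(s,\psi,Y)|\le C.
\end{equation}
At the two endpoints $u$ has opposite signs, with $|u|\ge ce^{L/2}\eps$.

\emph{The wait.} Flow for a further time $\Lambda^2$, stopping each orbit if $|u|$ reaches $e^{-L}$. We have $u'=u+O_*(\eps)$ and $s'=-s+O_*(\eps)$. Thus both endpoints are stopped, on opposite sides. Since the exits are transverse, the final value of $u$ is continuous in $\sigma$. Choose a minimal closed interval on which this value runs from $0$ to $e^{-L}$. Its interior points survive for the whole time, and by continuity so do its endpoints.

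Along these orbits, a tangent vector $v$ satisfies
\[
|v_u'-v_u|+|v_s'+v_s|\le C\eps|v|,\qquad|v_\psi'|\le C(|v_u|+|v_s|+\nu|v|),\qquad|v_Y'|\le C\nu|v|.
\]
Put $\Theta=(|v_s|+c_0|v_\psi|+|v_Y|)/|v_u|$ with $c_0>0$ small. Then
\[
\Theta'\le1-\Theta+C\nu(1+\Theta)+C\eps\,\Theta(1+\Theta),
\]
which is at most $2-\Theta/2$ as long as $\eps\Theta$ is small. By \eqref{transverse}, initially $\eps\Theta\le Ce^{-L}$. So $v_u$ never vanishes, and $\Theta\le5$ during the second half of the wait, because $\log(1/\eps)=O(\Lambda)$. During that half,
\[
|v_s/v_u|'\le-|v_s/v_u|+C\eps,\qquad|v_Y/v_u|'\le-\tfrac12|v_Y/v_u|+C\nu,\qquad|s|'\le-|s|+C\eps.
\]
The final curve is therefore a graph satisfying \eqref{arc}, with a constant that depends only on \eqref{system}. We take this constant as $C_1$.

During the wait, $\int|P_0|\le C\int(|u|+|s|)\le Ce^{-L}+o(1)$. By \eqref{melnikov}, the integral of $P_0e^{\ii\psi}$ over the whole time is $\pm|\cM|+O(e^{-L/2})$, and the integral of $|P_0|$ is bounded. Now \eqref{gain} follows from \eqref{Eprime}.
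\end{proof}

\section{Growth and decay at prescribed rates}\label{sec:rates}
We can now show that the length scales can follow any ray \eqref{exponents}, provided that the outer system has a suitable track.

\begin{theorem}\label{thm:rates}
In the setting of Section~\ref{sec:clusters}, let $a_0,\ldots,a_N$ satisfy \eqref{exponents}, and let $H_0\in\R$. Assume one of the following:
\begin{enumerate}
\item $a_N=1$, there is a track with $\iota_0=0$, and $I_0\in\R$ is arbitrary;
\item $a_N=0$, and $I_0=\iota_0$ for some track.
\end{enumerate}
Put $\alpha=4a_N-2a_0>0$. Then there is a global solution with $H=H_0$ and $I=I_0$ such that, as $t\to\infty$,
\[
e^{\ell_j}=t^{a_j/\alpha+o(1)}\quad(0\le j\le N),\qquad
\max_i|z_i|\asymp e^{\ell_N},\qquad\min_{i\ne j}|z_{ij}|\asymp e^{\ell_0}.
\]
There is also a global solution with the same $H$ and $I$ that lies in $\cR_{\Lambda(t)}$ at time $t$, where $\liminf\Lambda(t)<\infty=\limsup\Lambda(t)$.
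\end{theorem}
\begin{proof}
Define the target $E^*(\Lambda)=(q_ja_j\Lambda)_{1\le j\le N}$. The conservation laws reduce everything to keeping $E$ near its target.

\begin{claim}\label{claim}
We can choose $\eta>0$ and $C_0$ so that, for large $\Lambda$, at every point of $\cR_\Lambda$ with $H=H_0$, $I=I_0$ and $|E-E^*(\Lambda)|\le\eta$, the variable $Y$ is a fixed distance from the boundary of its range.
\end{claim}

We prove the claim at the end.

\emph{The first arc.} Set $s=\psi=0$ and all $\phi_j=0$. Take $\ell_j=a_j\Lambda_0$ for $1\le j<N$, and determine $\ell_N$ by $H_\out=q_Na_N\Lambda_0$. The remaining unknowns are $\ell_0$ and the position of $\xi$ on a short transversal to $\cK$. The equations $H=H_0$ and $I=I_0$ have the form
\[
q_0(\ell_0-a_0\Lambda_0)=\text{const}+O_*(\nu),\qquad\iota(\xi)=I_0e^{-2a_N\Lambda_0}+O_*(\nu),
\]
and $u$ enters them only through $W=O_*(\eps)$. The implicit function theorem gives a solution with $|\partial_uY|=O(\eps)$. This is an arc, and $E=E^*(\Lambda_0)+O(\nu)$ on it.

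\emph{Approaching a target.} Suppose that we have an arc on this level set with $|E-E^*(\Lambda)|\le\eta/2$. We will carry a piece of it onto an arc with $|E-E^*(\Lambda)|\le\eta/4$. On any arc, $E$ varies by only $O(\nu)$. So if we are not yet done, the distance to the target is at least $\eta/8$ everywhere on the arc. Let $e$ be the direction of $E^*(\Lambda)-E$ at one of its points.

Apply Lemma~\ref{lem:steer} $k=\lceil e^{2(a_N-a_0)\Lambda}/\Lambda^2\rceil$ times in a row, each time choosing the sign so that $\pm b(Y_0)\cdot e/\omega_*\ge0$. Call this a \emph{block}. By \eqref{Eprime} and the bound on $\int|P_0|$, the vector $E$ moves by at most $Ck\eps^2=o(1)$ during a block. Claim~\ref{claim} therefore justifies each application of the lemma.

Consider any orbit that survives the block. Each step takes physical time comparable to $r^2\Lambda^2$, so the block takes time comparable to $R^2$, with constants independent of $L$. During one step $b$ changes by $o(1)$. Lemma~\ref{lem:span} then gives
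\[
\sum_{\text{steps}}|b(Y_0)\cdot e|\ge ck,
\]
with $c$ independent of $L$. Fix $L$ so large that this dominates the errors in \eqref{gain}. Since $\tilde E-E=O(\eps^2)$ and $k\to\infty$, the change in $E$ over the block satisfies
\[
\Delta E\cdot e\ge ck\eps^2,\qquad|\Delta E|\le Ck\eps^2.
\]
So the distance to the target drops by at least $c\eps/\Lambda^2$ on every surviving orbit. We are done after at most $C\Lambda^2/\eps$ blocks, which take physical time at most $C\Lambda^2e^{\alpha\Lambda}$.

\emph{Moving the target.} Fix $\kappa>0$ so small that changing $\Lambda$ by $\kappa$ moves $E^*$ by at most $\eta/4$, and moves $\cR_\Lambda$ by less than the margin in Claim~\ref{claim}. After reaching one target we may replace $\Lambda$ by $\Lambda\pm\kappa$, as long as it remains at least $\Lambda_0$, and repeat. Any infinite walk of this kind determines nested closed pieces of the first arc. A point in their intersection gives a solution that follows the whole walk.

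By \eqref{Edot}, $|\dot E|\le Ce^{-\alpha\Lambda}$ in $\cR_\Lambda$. Also $E^*$ is not constant, by \eqref{exponents}. Reaching a large level $\Lambda$ thus takes time at least $ce^{\alpha\Lambda}$, so every unbounded walk gives a global solution. For the increasing walk, the two time bounds give $\log t=(\alpha+o(1))\Lambda$. This is the first solution in the statement; the comparisons for $\max|z_i|$ and $\min|z_{ij}|$ hold throughout $\cR_\Lambda$. An unbounded walk that returns to $\Lambda_0$ infinitely often gives the second.

\emph{Proof of Claim~\ref{claim}.} We have $I_\out=I_0+O(\nu R^2)$ and $H_\out=E_N+O(\nu)$, so
\[
\iota(\xi)=I_0e^{-2E_N/q_N}+o(1).
\]
This is $o(1)$ in the first case of the theorem and $\iota_0+O(\eta)+o(1)$ in the second. For small $\eta$, it places $\xi$ in a strictly smaller neighborhood of $\cK$ than $\cK'$. Next, Lemma~\ref{lem:average} bounds $|\ell_j-a_j\Lambda|$ for $j\ge1$, since $H_\out-q_N\ell_N$ is bounded on $\cK'$. Finally, $H_0=H_A+\sum E_j+W$ and \eqref{exponents} bound $|\ell_0-a_0\Lambda|$, since $H_A-q_0\ell_0$ is bounded on $\mathcal U$. Up to $o(1)$, these bounds do not depend on $C_0$. Choose $C_0$ to exceed them by $1$.
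\end{proof}

\section{Choosing the clusters}\label{sec:choose}
We now prove Theorem~\ref{thm:main}. We require that the No Translation and No Spiral Conditions hold, that all triples of one sign or with $Q<0$ are steerable, that all indefinite outer systems have a track with $\iota_0=0$, and that $Q(A)+Q(A')\ne0$ for disjoint triples. By Lemmas~\ref{lem:triple} and~\ref{lem:track}, this holds on an open set of full measure.

Write $M=m_{[n]}$ and $Q=Q([n])$. If $M>0$, the Definiteness Condition fails exactly when there are at least two positive masses and at least one negative mass. We will repeatedly use that masses $\pm(x,y,-z)$ with $x,y,z>0$ have $xy-z(x+y)<0$ whenever $z\ge\min(x,y)$ or $z>\max(x,y)/2$.

\begin{lemma}\label{lem:partition}
Let $n=6$ or $n\ge8$, let $M>0$, and suppose that the Definiteness Condition fails. Then there is a partition $A\sqcup B_1\sqcup B_2$ with $A$ a steerable triple and with an indefinite outer system, such that either
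\begin{enumerate}
\item[(i)] $Q(A)$ has the sign of $Q$, or
\item[(ii)] $Q(A)+Q(A')$ has the sign of $Q$ for some triple $A'\subseteq B_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let the positive masses be $p_1\le\cdots\le p_k$ and the negative ones be $-g_1,\ldots,-g_h$, with $g_1\le\cdots\le g_h$. A triple $A$ can be completed to an indefinite outer system in either of these situations:
\begin{itemize}
\item[(a)] $m_A>0$ and both signs occur outside $A$. We split the remaining vortices by sign.
\item[(b)] $m_A<0$ and some positive mass outside $A$ is less than $M-m_A$. We make that vortex a cluster by itself.
\end{itemize}

Suppose that $Q>0$. Then $M^2>\sum m_i^2$, so $M>p_k$. If $k\ge4$, three positive masses satisfy (a). Otherwise $h\ge3$, and three negative masses satisfy (b). Both choices give (i).

Now suppose that $Q<0$. We may assume that no triple with $Q(A)<0$ satisfies (a) or (b). Since $\sum_{i<j}p_ip_j\ge\frac12(p_1+\cdots+p_{k-1})\sum p_i$, we have
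\begin{equation}\label{negmass}
g_1+\cdots+g_h>\tfrac12(p_1+\cdots+p_{k-1}).
\end{equation}
If $h=1$, then $k\ge5$, so $g_1>p_1+p_2$ and $(p_1,p_2,-g_1)$ satisfies (b). Hence $h\ge2$. Moreover,
\begin{equation}\label{three}
h\ge3\quad\Longrightarrow\quad g_1+g_2>p_k,
\end{equation}
as otherwise $(-g_1,-g_2,p_k)$ satisfies (a). If $k=2$, then $h\ge4$, and \eqref{three} gives $M<0$. Hence $k\ge3$.

No $g_j$ lies in $(p_2/2,\,p_1+p_2)$ or in $[p_i,\,p_i+p_k)$ with $i<k$, since $(p_1,p_2,-g_j)$ or $(p_i,p_k,-g_j)$ would then satisfy (a). These intervals cover $(p_2/2,\,p_{k-1}+p_k)$. So each $g_j$ is either \emph{small}, at most $p_2/2$, or \emph{large}, greater than $p_{k-1}+p_k$.

If $g_2$ is small, then $h=2$ by \eqref{three}. So $k\ge4$, and \eqref{negmass} fails. Thus $g_2$ is large. If $g_1$ is small, then $A=(-g_1,-g_2,p_2)$ has $Q(A)<0$ and satisfies (b), because $M-m_A>g_2-p_2>p_1$. So all $g_j$ are large, and $M>0$ forces $k>2h$. Since $n\ne7$, we get $k\ge6$.

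Take $A=(p_1,p_2,p_3)$ and $B_2=(p_4)$, and let $B_1$ be the rest. Since $(p_1,p_2,-g_1)$ fails (b), we have $p_3\ge M+g_1-p_1-p_2>M$. So $m_{B_1}<0$, and the outer system is indefinite. For $A'=(p_5,p_6,-g_1)$,
\[
Q(A)+Q(A')<4p_5p_6-(p_5+p_6)^2\le0,
\]
which is (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The Definiteness Condition implies boundedness, and equal signs imply separation, by the results of \cite{MP} and \cite[Section 4]{Z} recalled in the introduction.

Suppose that the Definiteness Condition fails. We may assume $M>0$ and apply Lemma~\ref{lem:partition}. In case (i), let $a_N=1$, choose $a_1<\cdots<a_{N-1}$ slightly below $1$, and solve \eqref{exponents} for $a_0$. Since $\sum q_j=Q$, the number $a_0$ is close to $1-Q/Q(A)<1$, so the ordering in \eqref{exponents} holds.

In case (ii), list $A'$ first in $B_1$ and number its two nodes $1$ and $2$, so that $q_1+q_2=Q(A')$. For small $\sigma>0$, put $a_j=a_0+j\sigma$ for $j=1,2$ and $a_j=1-(N-j)\sigma$ for $j\ge3$. The solution $a_0$ of \eqref{exponents} is close to $1-Q/(Q(A)+Q(A'))<1$. In both cases the first case of Theorem~\ref{thm:rates} applies. This proves parts 1 and 2.

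For part 3, suppose that both signs occur. We need to apply Theorem~\ref{thm:rates} with $a_0<0$.

First suppose that some triple has $Q<0$. At least five other vortices remain, so there is a disjoint triple of one sign. Of these two triples, let $A$ be the one with smaller $|Q|$ and let $B_1$ be the other, with nodes $1$ and $2$. Let $B_2$ be the rest. Take $a_1<a_2$ close to $-1$, and $a_3<\cdots<a_N=0$ close to $0$. Then $a_0$ is close to $Q(B_1)/Q(A)<-1$, and the second case of Theorem~\ref{thm:rates} applies.

Now suppose that no triple has $Q<0$. Any four masses with two of each sign contain such a triple, so one sign occurs only once. We may assume that there is a single negative mass $-g$. Then $1/g>1/p+1/p'$ for any two positive masses $p,p'$. Let $A$ be three positive vortices, $B_1$ the other positive vortices, and $B_2$ the negative one. The outer system is indefinite, and $1/g>1/M_0+1/M_1$, so all $q_j$ are positive. Any choice $0<a_1<\cdots<a_N=1$ gives $a_0<0$, and the first case of Theorem~\ref{thm:rates} applies.
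\end{proof}

\section{A corollary and comments}
The last case above includes the masses for which \cite{Z} proves growth $O(t^a)$ with $a<1/2$. It shows that an exponent valid for that whole class cannot be smaller than $1/4$.

\begin{corollary}
Let $n\ge5$, $\kappa>1$ and $\sigma>0$. There is a nonempty open set of masses, with one negative mass whose absolute value is less than $1/\kappa$ times each positive mass, for which some solution satisfies $\max_i|z_i(t)|\ge t^{1/4-\sigma}$ for all large $t$.
\end{corollary}
\begin{proof}
Take the masses in $A$ near $1$, those in $B_1$ small and positive, and the single negative mass in $B_2$ smaller still, subject to the requirements of Section~\ref{sec:choose}. Then $q_j/q_0$ is small and positive for all $j\ge1$. With $0<a_1<\cdots<a_N=1$, the exponent $a_0$ is negative and close to $0$. So $1/\alpha$ is close to $1/4$.
\end{proof}

We end with the limits of the method.
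\begin{enumerate}
\item Parts 1 and 2 of Theorem~\ref{thm:main} also hold for $n=6$, by Lemma~\ref{lem:partition}. The same proof covers $n=7$ unless exactly five masses have the sign of $M$. For $n=5$ and masses near $(1,1,1,1,-7/4)$, every triple with $Q(A)Q>0$ leaves a definite outer system, so a different mechanism would be needed.
\item The exceptional set of masses is not explicit, since it contains the zeros of the Melnikov integrals. We make no claim about any particular list of masses.
\item Our solutions come from nested intervals. We do not know whether unbounded solutions have positive measure for generic masses.
\item All solutions constructed here are global. Deciding exactly which masses allow a collision in finite time would require sharp rates for every way of exchanging energy between scales, and we do not address it.
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{Aref} H.~Aref. Motion of three vortices. \emph{Phys. Fluids}, 22:393--400, 1979.
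\bibitem{BT} S.~Bolotin and D.~Treschev. Unbounded growth of energy in nonautonomous Hamiltonian systems. \emph{Nonlinearity}, 12:365--388, 1999.
\bibitem{CFL} X.~Cabr\'e, E.~Fontich, and R.~de la Llave. The parameterization method for invariant manifolds II: regularity with respect to parameters. \emph{Indiana Univ. Math. J.}, 52:329--360, 2003.
\bibitem{CMNO} M.~S.~A.~C. Castilla, V.~Moauro, P.~Negrini, and W.~M. Oliva. The four positive vortices problem: region of chaotic behavior and the non-integrability. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 59:99--115, 1993.
\bibitem{DLS} A.~Delshams, R.~de la Llave, and T.~M. Seara. A geometric approach to the existence of orbits with unbounded energy in generic periodic perturbations by a potential of generic geodesic flows of $\mathbb T^2$. \emph{Comm. Math. Phys.}, 209:353--392, 2000.
\bibitem{DG} M.~Donati and L.~Godard-Cadillac. H\"older regularity for collapses of point vortices. arXiv:2111.14230.
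\bibitem{GS} T.~Gallay and V.~\v Sver\'ak. The three-vortex system: Hopf fibration, symplectic reduction, and near-collisions. arXiv:2609.10847.
\bibitem{GT} V.~Gelfreich and D.~Turaev. Unbounded energy growth in Hamiltonian systems with a slowly varying parameter. \emph{Comm. Math. Phys.}, 283:769--794, 2008.
\bibitem{IS} S.~Ibrahim and S.~Shen. Long-time stability of hierarchical point vortex configurations. arXiv:2609.23719.
\bibitem{Kh} K.~M. Khanin. Quasi-periodic motions of vortex systems. \emph{Physica D}, 4:261--269, 1982.
\bibitem{MP} C.~Marchioro and M.~Pulvirenti. \emph{Mathematical theory of incompressible nonviscous fluids}, chapter 4. Springer, 1994.
\bibitem{NS} E.~Novikov and Y.~Sedov. Vortex collapse. \emph{Sov. Phys. JETP}, 50:297--301, 1979.
\bibitem{Tr} D.~Treschev. Evolution of slow variables in a priori unstable Hamiltonian systems. \emph{Nonlinearity}, 17:1803--1841, 2004.
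\bibitem{Z} S.~Zbarsky. Bounds on growth and impossibility of collapse for point vortex systems. arXiv:2402.07316.
\bibitem{Zi} S.~L. Ziglin. Nonintegrability of a problem on the motion of four point vortices. \emph{Soviet Math. Dokl.}, 21:296--299, 1980.
\end{thebibliography}
\end{document}
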